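\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,graphicx}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ot}{\otimes}
\newcommand{\un}[1]{\langle #1\rangle}
\newcommand{\AR}{\widetilde{\mathrm R}}
\newcommand{\cw}{\mathrm{cw}_2}
\newcommand{\Ws}{\mathsf W}
\newcommand{\Ds}{\mathsf D}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\sdsum}{\scalebox{1.4}{$\boxplus$}}

\begin{document}

\title{Small complete tensors for Strassen's conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}
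\maketitle

\begin{abstract}
Spectral points are the monotone, additive and multiplicative functions on tensors that govern asymptotic rank in Strassen's duality theory. The main explicit examples are the quantum functionals. We prove that a spectral point which agrees with a quantum functional on three qubits, that is, on $\C^2\ot\C^2\ot\C^2$, is bounded by that functional on \emph{every} complex $3$-tensor and equals it on every tight tensor. The same conclusion holds for any spectral point that takes the value $3$ on the $3\times3\times3$ Coppersmith--Winograd tensor $\cw_2$.
As a consequence, the following are equivalent: $\cw_2$ has asymptotic rank $3$; the asymptotic rank conjecture for tight tensors, for free tensors, and for all tensors; and Strassen's conjecture on the asymptotic spectrum of tight tensors.

The proof rests on a heredity criterion: when a spectral point takes its entropic value on a graded tensor, it satisfies the corresponding upper bound on every semidirect sum of blocks, however atypical the blocks are. This lets us pass from three qubits to three points on a projective line, from there to all vector configurations, and finally to all tensors.
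\end{abstract}

\section{Introduction}

A $3$-tensor is an array of complex numbers with three indices, which we write as a trilinear form $T=\sum_{i,j,k}T_{ijk}\,x_iy_jz_k$. The amortized cost of the associated bilinear map is measured by the asymptotic rank $\AR(T)=\lim_{N}\mathrm R(T^{\ot N})^{1/N}$. For the $2\times 2$ matrix multiplication tensor $\un{2,2,2}$ this number is $2^\omega$, where $\omega$ is the matrix multiplication exponent.

Much of the theory is organized by the shape of the support. A support is \emph{tight} if there are injective integer-valued functions $u_1,u_2,u_3$ with $u_1(i)+u_2(j)+u_3(k)=0$ on it. It is \emph{free} if any two coordinates of an element determine the third. A tensor is tight, or free, if it has such a support in some basis. Tight tensors are free. Generic tensors of large format are not, and explicit non-free tensors were found by van den Berg, Christandl, Lysikov, Nieuwboer, Walter and Zuiddam~\cite{nonfree}.

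These classes come with a ladder of conjectures. Coppersmith and Winograd~\cite{CW90} observed that $\omega=2$ would follow if
\[
\cw_2=\sum_{i=1}^2\,(x_0y_iz_i+x_iy_0z_i+x_iy_iz_0)
\]
had asymptotic rank $3$. Strassen's asymptotic rank conjecture~\cite{Str94} asserts that $\AR(T)\le n$ for all tight $n\times n\times n$ tensors. The same question has been posed for free tensors~\cite{CGLVW} and for all tensors~\cite[Problem~15.5]{BCS}. In a different direction, Strassen conjectured that on tight tensors every spectral point is one of his support functionals~\cite[Conj.~5.3]{Str94}. To our knowledge, no argument was known that leads from a weaker one of these statements to a stronger one.

\subsubsection*{Main results}

We show that the ladder collapses, and that it does so for each spectral point separately. Let $\Theta$ be the set of probability vectors $(\theta_1,\theta_2,\theta_3)$, and for $\theta\in\Theta$ let $F_\theta$ be the quantum functional. Definitions are recalled in Section~\ref{sec:prelim}.

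\begin{theorem}\label{thm:main}
For every spectral point $\varphi$ of complex $3$-tensors, the following are equivalent:
\begin{enumerate}[label=\upshape(\arabic*)]
\item $\varphi(\cw_2)=3$;
\item there is $\theta\in\Theta$ such that $\varphi(T)=F_\theta(T)$ for all $T\in\C^2\ot\C^2\ot\C^2$;
\item there is $\theta\in\Theta$ such that $\varphi(T)=F_\theta(T)$ for all tight tensors $T$;
\item there is $\theta\in\Theta$ such that $\varphi(T)\le F_\theta(T)$ for all tensors $T$.
\end{enumerate}
\end{theorem}

Condition (2) concerns only four numbers: the values of $\varphi$ on the three EPR pairs and on the W state
\[
\Ws=x_1y_0z_0+x_0y_1z_0+x_0y_0z_1 .
\]
So a spectral point that exceeds $F_\theta$ on any tensor, of any size and free or not, already differs from $F_\theta$ on three qubits.

\begin{corollary}\label{cor:main}
The following are equivalent:
\begin{enumerate}[label=\upshape(\alph*)]
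\item $\AR(\cw_2)=3$;
\item $\AR(T)\le n$ for all $n$ and all tight $T\in\C^n\ot\C^n\ot\C^n$;
\item $\AR(T)\le n$ for all $n$ and all free $T\in\C^n\ot\C^n\ot\C^n$;
\item the asymptotic rank of every complex $3$-tensor is its largest flattening rank;
\item every spectral point agrees with a quantum functional on all tight tensors;
\item every spectral point agrees with a quantum functional on $\C^2\ot\C^2\ot\C^2$.
\end{enumerate}
\end{corollary}

The passage from tight to arbitrary tensors also has a quantitative form, with a separate and short proof. Let $\sigma$ be the least real number such that $\AR(T)\le n^\sigma$ for all $n$ and all $n\times n\times n$ tensors $T$. Define $\sigma_{\mathrm{tight}}$ and $\sigma_{\mathrm{free}}$ in the same way for the two subclasses. We write $\un n$ for the unit tensor of size $n$.

\begin{theorem}\label{thm:envelope}
For every $T\in\C^n\ot\C^n\ot\C^n$, the tensor $T\ot\un n$ is a degeneration of a tight tensor of format $3n^2\times3n^2\times3n^2$. Consequently
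\[
\sigma_{\mathrm{tight}}\le\sigma_{\mathrm{free}}\le\sigma\le2\sigma_{\mathrm{tight}}-1 .
\]
\end{theorem}

\subsubsection*{Motivation}

One reason for studying non-free tensors in~\cite{nonfree} was the possibility that they behave differently from free tensors in the theory of asymptotic spectra. Sakabe, Do\u gan and Walter~\cite{SDW} have since shown that they do not separate the quantum functionals of~\cite{CVZ} from the support functionals of~\cite{Str91}. That result concerns these two explicit families. It leaves open whether some other spectral point could equal $F_\theta$ on free tensors and be larger on non-free ones. Theorem~\ref{thm:main} rules this out.

The closest earlier result is due to Alman, Li and Pratt~\cite{ALP}. They prove that for $\theta$ on the boundary of $\Theta$, the functional $F_\theta$ is the only spectral point with its values on matrix multiplication tensors. Theorem~\ref{thm:main} covers the interior of $\Theta$ using one further test tensor. Its conclusion is weaker than theirs in one respect: outside the tight tensors we obtain only an upper bound. Kaski and Micha\l ek~\cite{KM} construct infinite sequences of tensors that are universal for the asymptotic rank conjecture, separately for the tight and the general version. By Corollary~\ref{cor:main}, one fixed tensor decides both versions. In particular, the consequences of the conjecture for set cover~\cite{BK,Pratt} already follow from $\AR(\cw_2)=3$.

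Our proof uses the laser method and hashing~\cite{Str87,Str91,CW90}, the superadditivity inequality behind OpenAI's bound $\omega\le9/4$~\cite{OAI} in the formulation of Li~\cite{Li}, and a theorem of Lotti and Romani on rectangular matrix multiplication~\cite{LR}.

We do not decide whether the statements in Corollary~\ref{cor:main} are true. A spectral point with value $2^{9/4}$ on $\un{2,2,2}$ has recently been announced; see the account in~\cite[\S5]{ETG}. We have not verified this claim and do not use it. If it is correct, then all six statements fail. Theorems~\ref{thm:main} and~\ref{thm:envelope} hold in either case, and the first then shows that every spectral point violating Strassen's conjectures is visible on three qubits. We do not know whether $\Ws$ can be omitted from condition~(2), which would make $\omega=2$ a seventh equivalent statement.

\subsubsection*{Organization of the paper}

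Section~\ref{sec:prelim} collects the facts about spectral points that we need. Section~\ref{sec:criterion} proves the heredity criterion. In Section~\ref{sec:small} we apply it to pass from $\Ws$ and $\cw_2$ to an explicit $3\times3\times2$ tensor. In Section~\ref{sec:all} we pass from that tensor to all tensors and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Appendix~\ref{sec:envelope} proves Theorem~\ref{thm:envelope}.

\section{Spectral points and quantum functionals}\label{sec:prelim}

\subsubsection*{Notation}

We put $[n]=\{0,\dots,n-1\}$. The logarithm $\log$ and the Shannon entropy $H$ are in base $2$. The \emph{format} of $T\in V^1\ot V^2\ot V^3$ is the triple of dimensions of the $V^i$. We do not assume conciseness, and we regard the format as part of the data.

We write $S\le T$ if $S$ is a restriction of $T$, meaning that it is obtained by applying linear maps to the three factors. We use only one kind of degeneration besides restriction. If the variables are given integer weights so that every term of $T$ has non-negative total weight, then $T$ degenerates to the sum of its terms of weight zero.

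The unit tensor is $\un m=\sum_{j\in[m]}x_jy_jz_j$, and the EPR pairs are
\[
E_1(m)=\sum_{j\in[m]}x\,y_jz_j,\qquad E_2(m)=\sum_{j\in[m]}x_j\,y\,z_j,\qquad E_3(m)=\sum_{j\in[m]}x_jy_j\,z .
\]
The matrix multiplication tensors are the Kronecker products $E_1(a)\ot E_2(b)\ot E_3(c)$.

\subsubsection*{Spectral points}

\begin{definition}[Spectral point]
A spectral point is a function $\varphi$ from tensors to non-negative reals that is monotone under restriction, additive under direct sums, multiplicative under Kronecker products, and satisfies $\varphi(\un1)=1$.
\end{definition}

Since $S+T\le S\oplus T$, spectral points are subadditive: $\varphi(S+T)\le\varphi(S)+\varphi(T)$.

\begin{theorem}[\cite{Str88}]\label{thm:duality}
Spectral points are monotone under degeneration, and $\AR(T)=\max_\varphi\varphi(T)$ for every tensor $T$.
\end{theorem}

The function $m\mapsto\varphi(E_i(m))$ is monotone and multiplicative, and lies between $1$ and $m$. Hence there is a vector $\theta(\varphi)=(\theta_1,\theta_2,\theta_3)\in[0,1]^3$ with
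\[
\varphi(E_i(m))=m^{1-\theta_i}\qquad\text{for all }m\ge1 .
\]

\subsubsection*{Quantum functionals via supports}

For a probability distribution $P$ on a set of triples, let $P_1,P_2,P_3$ be its marginals. For $\theta\in\Theta$ and $T\neq0$ put
\begin{equation}\label{eq:F}
F_\theta(T)=\min_{\text{bases}}\ \max_{P\text{ on }\supp T}2^{\sum_i\theta_iH(P_i)},
\end{equation}
and put $F_\theta(0)=0$. This is Strassen's upper support functional~\cite{Str91}. By~\cite{SDW} it equals the quantum functional of~\cite{CVZ}, which is defined by maximizing the same expression over the moment polytope. Only formula~\eqref{eq:F} enters our proofs.

\begin{theorem}[{\cite[Lem.~5.1]{Str91}, see also~\cite[Thm.~4.4]{CVZ}}]\label{thm:tight}
If $T$ has tight support and $P$ is a distribution on $\supp T$, then the asymptotic subrank of $T$ is at least $\min_i2^{H(P_i)}$. In particular, $\varphi(T)\ge\min_i2^{H(P_i)}$ for every spectral point~$\varphi$.
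\end{theorem}

We need the following weighted form.

\begin{lemma}\label{lem:lower}
Let $\varphi$ be a spectral point and $\theta=\theta(\varphi)$. If $T$ has tight support and $P$ is a distribution on $\supp T$, then $\varphi(T)\ge2^{\sum_i\theta_iH(P_i)}$. In particular, $\theta_1+\theta_2+\theta_3\le1$.
\end{lemma}

\begin{proof}
Let $m_i=\lceil2^{NH(P_i)}\rceil$. The tensor $T^{\ot N}\ot E_1(m_1)\ot E_2(m_2)\ot E_3(m_3)$ has tight support. The product of $P^{\ot N}$ with three uniform distributions has all marginal entropies at least $N\sum_iH(P_i)$. By Theorem~\ref{thm:tight},
\[
\varphi(T)^N\prod_im_i^{1-\theta_i}\ge2^{N\sum_iH(P_i)} .
\]
Take $N$-th roots and let $N\to\infty$. The last claim is the case $T=\un2$.
\end{proof}

\subsubsection*{Semidirect sums}

Following~\cite{Li}, the \emph{semidirect sum} of $S\in U^1\ot U^2\ot V^3$ and $T\in V^1\ot V^2\ot V^3$ is
\[
S\boxplus T=S+T\in(U^1\oplus V^1)\ot(U^2\oplus V^2)\ot V^3 .
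\]
Thus the summands have separate $x$- and $y$-variables and common $z$-variables. Kronecker products distribute over $\boxplus$, and the semidirect sum of $m$ copies of $T$ is $T\ot E_3(m)$. When we speak of a semidirect sum of members of a family, members may be repeated or omitted.

\begin{theorem}[{\cite{OAI}, in the form of~\cite[\S2.1]{Li}}]\label{thm:super}
Let $\varphi$ be a spectral point with $\varphi(E_3(m))=m^p$ and $p>0$. Then $\varphi(S\boxplus T)^{1/p}\ge\varphi(S)^{1/p}+\varphi(T)^{1/p}$.
\end{theorem}

\section{A heredity criterion for the dimension bound}\label{sec:criterion}

From here to the end of Section~\ref{sec:alltensors}, we fix a spectral point $\varphi$ such that
\begin{equation}\label{eq:standing}
\theta:=\theta(\varphi)\in\Theta\qquad\text{and}\qquad p:=1-\theta_3=\theta_1+\theta_2>0 .
\end{equation}
For $T$ of format $(n_1,n_2,n_3)$ put
\[
\rho(T)=\frac{\varphi(T)}{n_1^{\theta_1}n_2^{\theta_2}n_3^{\theta_3}} .
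\]
We say that $T$ satisfies the \emph{dimension bound} if $\rho(T)\le1$. The function $\rho$ is multiplicative, and it equals $1$ on unit tensors and on matrix multiplication tensors.

\begin{definition}[Graded tensor]
A \emph{grading} of $T\in V^1\ot V^2\ot V^3$ consists of decompositions $V^i=\bigoplus_aV^i_a$, indexed by \emph{labels} $a\in\Z^\ell$, such that every non-zero \emph{block} $T_s\in V^1_{s_1}\ot V^2_{s_2}\ot V^3_{s_3}$ of $T$ satisfies $s_1+s_2+s_3=0$. We write $\Phi$ for the set of triples $s$ with $T_s\ne0$.
\end{definition}

The power $T^{\ot k}$ is graded by sequences of labels. Its blocks are products of blocks of $T$ and are indexed by $\Phi^k$.

Let $(T_j)_{j\in J}$ be tensors with a common third space. We say that a finite group $\Gamma$ \emph{permutes} them if $\Gamma$ acts on $J$, and linearly on the third space, so that for all $g$ and $j$ the tensors $(\mathrm{id}\ot\mathrm{id}\ot g)T_j$ and $T_{gj}$ differ only by isomorphisms of the first two spaces.

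\begin{theorem}[Heredity criterion]\label{thm:heredity}
Let $T$ be graded and let $P$ be a strictly positive distribution on $\Phi$. For each third label $c$, let a finite group $\Gamma_c$, possibly trivial, permute the blocks with third label $c$. Suppose that:
\begin{enumerate}[label=\upshape(\roman*)]
\item $P$ is constant on each orbit, and $P(s)=f_1(s_1)f_2(s_2)f_3(s_3)$ on $\Phi$ for some functions $f_i$;
\item for each orbit $O\subseteq\Phi$, the tensor $T_O=\sdsum_{s\in O}T_s$ satisfies $\rho(T_O)\ge1$;
\item $\log\varphi(T)\le\sum_i\theta_i\bigl(H(P_i)+\sum_aP_i(a)\log\dim V^i_a\bigr)$.
\end{enumerate}
Then, for every $k\geq1$, every semidirect sum of blocks of $T^{\ot k}$ with a common third label satisfies the dimension bound.
\end{theorem}

The blocks in the conclusion need not be typical for $P$, and there is no error term. This is what allows the criterion to be applied repeatedly.

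The proof has two ingredients. The first bounds the cost of giving each block its own $x$- and $y$-variables. For a graded tensor put
\[
\widehat T=\bigoplus_c\ \sdsum_{s\in\Phi,\ s_3=c}T_s .
\]
The argument is a form of asymmetric hashing~\cite{CW90,DWZ}, with square weights as in~\cite{Str87,OAI}.

\begin{lemma}\label{lem:cut}
Let $T$ be graded and let $L_1,L_2$ be positive integers with maximum $L$. Suppose that each first label occurs in at most $L_1$ elements of $\Phi$, that each second label occurs in at most $L_2$, and that all entries of all labels lie in $[-L,L]$. Then
\[
\varphi(\widehat T)\le16\bigl(1+8\ln(L|\Phi|)\bigr)\,L_1^{\theta_1}L_2^{\theta_2}\,\varphi(T).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:cutsym}
\varphi(\widehat T)\le(1+8\ln|\Phi|)\,(8L)^p\,\varphi(T).
\end{equation}
Choose a prime $q$ with $4L<q\le8L$. For $\lambda\in\F_q^\ell$ and $\mu_1,\mu_2\in\F_q$, define
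\[
h_1(a)=\lambda\cdot a+\mu_1,\qquad h_2(b)=\lambda\cdot b+\mu_2,\qquad h_3(c)=-\lambda\cdot c+\mu_1+\mu_2,
\]
and view these residues as integers in $[q]$. Delete the first labels with $h_1>q/2$ and the second labels with $h_2>q/2$. Every remaining triple $(a,b,c)\in\Phi$ satisfies $h_1(a)+h_2(b)=h_3(c)$ in $\Z$.

Take the Kronecker product with $E_3(q)$, indexed by the integers $j$ with $|j|<q/2$. Give the spaces $V^1_a\ot e_j$, $V^2_b\ot e_j$ and $V^3_c$ the respective weights
\[
2h_1(a)^2-2jh_1(a)+j^2,\qquad 2h_2(b)^2+2jh_2(b),\qquad -h_3(c)^2 .
\]
On a remaining triple these add up to $(h_1(a)-h_2(b)-j)^2$. So $T\ot E_3(q)$ degenerates to a tensor containing each remaining block exactly once, at $j=h_1(a)-h_2(b)$.

Call a remaining triple $(a,b,c)$ \emph{isolated} if $\Phi$ contains no other triple $(a,b',c')$ with $h_2(b')=h_2(b)$, and no other triple $(a',b,c')$ with $h_1(a')=h_1(a)$. After the degeneration, an isolated block shares neither its first nor its second space with another block. By deleting first spaces we can thus obtain the semidirect sum, over $V^3$, of any set of isolated blocks. Such a sum has value at most $q^p\varphi(T)$.

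Now choose $\lambda,\mu_1,\mu_2$ uniformly at random. Whatever $\lambda$ is, a given triple remains with probability at least $1/4$. Distinct labels are distinct modulo $q$, so each of the at most $2L$ possible collisions has probability $1/q$, and these events depend only on $\lambda$. Hence a given triple is isolated with probability at least $1/8$. For any subset of $\Phi$, some choice therefore isolates at least an eighth of it. Greedily, we partition $\Phi$ into at most $1+8\ln|\Phi|$ sets, each isolated for some choice. Subadditivity gives~\eqref{eq:cutsym}.

For the lemma, assume by symmetry that $L=L_1\ge L_2$, and let $k=\lceil L_1/L_2\rceil\le L$. Grade $T'=T\ot E_2(k)$ so that its blocks have labels $((a,j),(b,0),(c,-j))$ with $j\in[k]$. Each first or second label of $T'$ occurs in at most $2L_1$ blocks, and $\widehat{T'}=\un k\ot\widehat T$. By~\eqref{eq:cutsym},
\[
k\,\varphi(\widehat T)\le\bigl(1+8\ln(k|\Phi|)\bigr)(16L_1)^p\,k^{1-\theta_2}\varphi(T).
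\]
It remains to note that $L_1^pk^{-\theta_2}\le L_1^{\theta_1}L_2^{\theta_2}$.
\end{proof}

The second ingredient compares a symmetric semidirect sum with its parts.

\begin{lemma}\label{lem:homog}
Let $Y=\sdsum_{j\in J}T_j$ with $|J|=n$, and suppose that a finite group $\Gamma$ permutes the $T_j$ transitively.
\begin{enumerate}[label=\upshape(\arabic*)]
\item Every semidirect sum $Z$ of the $T_j$ satisfies $\rho(Z)\le\rho(Y)$.
\item If $Z$ is the semidirect sum over an $m$-element subset of $J$, then $\rho(Y)\le\bigl(1+\frac nm\ln n\bigr)\rho(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g\in\Gamma$, let $gZ\cong Z$ be obtained by replacing each summand $T_j$ by $T_{gj}$.

(1) Let $Z$ have $m$ summands, counted with multiplicity. By transitivity, $\sdsum_{g\in\Gamma}gZ$ is isomorphic to $Y\ot E_3(m|\Gamma|/n)$. Theorem~\ref{thm:super} gives $|\Gamma|\,\varphi(Z)^{1/p}\le(m|\Gamma|/n)\,\varphi(Y)^{1/p}$, that is, $\varphi(Z)/m^p\le\varphi(Y)/n^p$. All $T_j$ have the same format, so this is the claim.

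(2) A random translate of the subset contains a given index with probability $m/n$. So $J$ is covered by at most $1+\frac nm\ln n$ translates, and $Y$ is a sum of that many restrictions of $Z$. The format of $Y$ is at least that of $Z$ in each component, so subadditivity gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heredity}]
The \emph{profile} of a sequence of elements of $\Phi$ records how many of its entries lie in each orbit. We let $N\to\infty$ and write $A\approx B$ if $|\log(A/B)|=o(N)$. Choose distributions $Q=Q^{(N)}$ on $\Phi$ with $NQ$ integral and $Q\to P$, and put $K=2^{NH(P)}$.

Let $N_i$ be the number of sequences of $i$-th labels of length $N$ and type $Q_i$. The corresponding spaces of $T^{\ot N}$ all have the same dimension $D_i$. By (iii) and the usual estimate for multinomial coefficients,
\begin{equation}\label{eq:hyp}
\varphi(T)^N\le2^{o(N)}\prod_i(N_iD_i)^{\theta_i}.
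\end{equation}

Consider three subsets of $\Phi^N$:
\begin{itemize}
\item $\Phi_0$, the sequences of type $Q$;
\item $\Phi_1$, the sequences with marginal types $Q_1,Q_2,Q_3$;
\item $\Phi_2$, the sequences with profile $(NQ(O))_O$.
\end{itemize}
We have $\Phi_0\subseteq\Phi_1\cap\Phi_2$ and $|\Phi_0|\approx K$. By (i), all sequences in $\Phi_1\cup\Phi_2$ have the same probability $\prod_sP(s)^{NQ(s)}\approx1/K$ under $P^{\ot N}$. Therefore $|\Phi_1|\approx|\Phi_2|\approx K$.

\emph{Step 1: typical blocks.} The blocks indexed by $\Phi_1$ form a graded restriction $T'$ of $T^{\ot N}$. By symmetry, each of its $i$-th labels occurs in $|\Phi_1|/N_i$ blocks. The entries of its labels are bounded by a positive integer $B$ independent of $N$. Lemma~\ref{lem:cut} with $L_i=B|\Phi_1|/N_i$, together with~\eqref{eq:hyp}, gives
\[
\varphi(\widehat{T'})\le2^{o(N)}K^pN_3^{1-p}\prod_iD_i^{\theta_i}.
\]
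For a third label $c$ of type $Q_3$, let $Y_0(c)$ and $Y_2(c)$ be the semidirect sums of all blocks with third label $c$ indexed by $\Phi_0$ and by $\Phi_2$, respectively. Both have $\approx K/N_3$ summands of format $(D_1,D_2,D_3)$. The tensor $\widehat{T'}$ restricts to $\bigoplus_cY_0(c)$, a direct sum of $N_3$ isomorphic tensors. Dividing by $N_3$ yields $\rho(Y_0(c))\le2^{o(N)}$.

The groups $\Gamma_{c_1},\dots,\Gamma_{c_N}$, together with the permutations of positions that fix $c$, generate a finite group that permutes the summands of $Y_2(c)$ transitively. Lemma~\ref{lem:homog}(2) gives $\rho(Y_2(c))\le2^{o(N)}$. By Lemma~\ref{lem:homog}(1),
\begin{equation}\label{eq:typical}
\rho(Z')\le2^{o(N)}\quad\text{for every semidirect sum $Z'$ of summands of }Y_2(c),
\end{equation}
uniformly in $c$ and $Z'$.

\emph{Step 2: blocks of one profile.} Let $Z$ be as in the theorem, and suppose that all its summands have the same profile $\tau$. Since $P$ is strictly positive, there is $\delta>0$ with $\delta\tau(O)<P(O)$ for every orbit $O$. Put $t=\lfloor\delta N\rfloor$. For large $N$ we can form
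\[
Z'=Z^{\ot t}\ot\bigotimes_OT_O^{\ot(NQ(O)-t\tau(O))}.
\]
This is a semidirect sum of summands of $Y_2(c)$ for a single $c$. By (ii) and~\eqref{eq:typical}, we have $\rho(Z)^t\le\rho(Z')\le2^{o(N)}$. Hence $\rho(Z)\le1$.

\emph{Step 3: arbitrary blocks.} For general $Z$, group the summands of $Z^{\ot N}$ by profile. There are at most $(kN+1)^{|\Phi|}$ groups. Each satisfies the dimension bound by Step~2, and its format is at most that of $Z^{\ot N}$. Subadditivity gives $\rho(Z)^N\le(kN+1)^{|\Phi|}$, so $\rho(Z)\le1$.
\end{proof}

We end this section with a way to delete slices without losing the dimension bound. For $A\in\C^r\ot\C^r\ot\C^I$ and $G\subseteq I$, let $A|_G\in\C^r\ot\C^r\ot\C^G$ be obtained by setting $z_g=0$ for $g\notin G$. We call the tensors $xyz_g$ of format $(1,1,|I|)$, for $g\in I$, the \emph{coordinate points}.

\begin{lemma}\label{lem:delete}
Suppose that every semidirect sum of copies of $A$ and coordinate points satisfies the dimension bound. Then so does $A|_G$, for every non-empty $G\subseteq I$.
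\end{lemma}

\begin{proof}
Let $Z$ be the semidirect sum of $|G|$ copies of $A$ and of $r$ copies of $xyz_g$ for each $g\notin G$. Its format is $(r|I|,r|I|,|I|)$, so $\varphi(Z)\le r^p|I|$. Give weight $1$ to the $z_g$ with $g\notin G$, weight $-1$ to the $x$-variables of the coordinate points, and weight $0$ to all other variables. Then $Z$ degenerates to
\[
\bigl(A|_G\ot E_3(|G|)\bigr)\oplus\bigl(\un{|I|-|G|}\ot E_3(r)\bigr).
\]
Thus $|G|^p\varphi(A|_G)+(|I|-|G|)r^p\le r^p|I|$, which says that $\varphi(A|_G)\le r^p|G|^{1-p}$.
\end{proof}

\section{From three qubits to three points on a line}\label{sec:small}

To vectors $v_h\in\C^c$, $h\in[r]$, we associate the tensor
\[
D(v)=\sum_{h\in[r]}x_hy_h\sum_{g\in[c]}v_{hg}z_g
\]
of format $(r,r,c)$. It is a semidirect sum with one summand for each vector. Any three pairwise non-proportional vectors in $\C^2$ give a tensor isomorphic to
\[
\Ds=x_0y_0z_0+x_1y_1z_1+x_2y_2(z_0+z_1).
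\]
We keep the assumption~\eqref{eq:standing} and prove the following.

\begin{theorem}\label{thm:small}
Suppose that $\varphi(\cw_2)\le3$, or that all $\theta_i$ are positive and $\varphi(\Ws)\le F_\theta(\Ws)$. Then $\Ds$ satisfies the dimension bound.
\end{theorem}

Over $\C$, the bilinear forms $u_1v_1+u_2v_2$ and $u_1v_2+u_2v_1$ are congruent. We may therefore identify $\cw_2$ with $\sum x_iy_jz_k$, summed over the permutations $(i,j,k)$ of $(0,1,2)$. This support is tight, and Theorem~\ref{thm:tight} shows that every spectral point is at least $3$ on $\cw_2$.

The first step only uses the criterion for a single block, where it amounts to the usual laser method.

\begin{lemma}\label{lem:W}
If all $\theta_i$ are positive and $\varphi(\Ws)\le F_\theta(\Ws)$, then $\varphi(\cw_2)\le3$.
\end{lemma}

\begin{proof}
Let $\eta$ be the binary entropy function, and let the probability vector $\pi$ maximize $\sum_i\theta_i\eta(\pi_i)$. By~\eqref{eq:F}, $\log\varphi(\Ws)\le\sum_i\theta_i\eta(\pi_i)$. All $\pi_i$ are positive, since moving mass $\varepsilon$ to a vanishing coordinate $i$ gains at least $\theta_i\varepsilon\log(1/\varepsilon)$ and loses $O(\varepsilon)$.

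We have $\Ws^{\ot3}=\sum x_{I_1}y_{I_2}z_{I_3}$, summed over all ordered partitions of $[3]$ into three possibly empty parts. Grade it by the labels $|I_i|-1$. To the block with part sizes $(a_1,a_2,a_3)$ give probability $6\prod_i\pi_i^{a_i}/a_i!$, and take all groups trivial.

Condition (i) of Theorem~\ref{thm:heredity} is clear. Each block has tight support, and the uniform distribution on this support has uniform marginals, so (ii) follows from Lemma~\ref{lem:lower}. The expression multiplying $\theta_i$ in (iii) is the entropy $3\eta(\pi_i)$ of a random subset of $[3]$ that contains each element independently with probability $\pi_i$. So (iii) holds too. The block with sizes $(1,1,1)$ is $\cw_2$, which therefore satisfies the dimension bound.
\end{proof}

Next, for $d\ge1$, consider the tensor of format $(2d^2,2d^2,d^4)$ given by
\[
X_d=\sum_{r\in[d]^4}\bigl(x_{r_1r_2}\,y_{r_3r_4}+x'_{r_1r_3}\,y'_{r_2r_4}\bigr)z_r .
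\]
It is a semidirect sum of two matrix multiplication tensors that factor the third space in different ways.

\begin{lemma}\label{lem:X}
If $\varphi(\cw_2)\le3$, then $\rho(X_d)\le1$ whenever $d=2^k$ with $k\ge1$.
\end{lemma}

\begin{proof}
Grade $\cw_2$ by giving, in each factor, the label $2$ to index $0$ and the label $-1$ to indices $1$ and $2$. The three blocks are isomorphic to $E_1(2)$, $E_2(2)$ and $E_3(2)$. With $P$ uniform and trivial groups, (i) and (ii) hold, and (iii) reads $\varphi(\cw_2)\le3$.

Up to renaming variables, the blocks of $\cw_2^{\ot4k}$ with third label $(-1,\dots,-1)$ are the tensors
\[
\sum_{r\in\{1,2\}^{4k}}x_{r|_J}\,y_{r|_{[4k]\setminus J}}\,z_r,\qquad J\subseteq[4k],
\]
with common $z$-variables. Split $[4k]$ into four sets $J_1,\dots,J_4$ of size $k$. Then $X_d$ is the semidirect sum of the blocks for $J_1\cup J_2$ and $J_1\cup J_3$, so Theorem~\ref{thm:heredity} gives the claim.
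\end{proof}

A third application of the criterion reaches arbitrary bipartite graphs.

\begin{lemma}\label{lem:graph}
If $\rho(X_d)\le1$, then every non-empty $G\subseteq[d]^2$ satisfies
\[
\varphi\Bigl(\sum_{(i,j)\in G}x_iy_jz_{ij}\Bigr)\le d^p|G|^{1-p}.
\]
\end{lemma}

\begin{proof}
Grade $X_d$ by
\begin{align*}
x_{r_1r_2}&\mapsto(1,\,r_1+r_2,\,0),& y_{r_3r_4}&\mapsto(-1,\,0,\,r_3+r_4),& z_r&\mapsto(0,\,-r_1-r_2,\,-r_3-r_4),\\
x'_{r_1r_3}&\mapsto(0,\,r_1,\,r_3),& y'_{r_2r_4}&\mapsto(0,\,r_2,\,r_4).
\end{align*}
The $z$-variables with a given label $c$ form a rectangular matrix. Its rows are the pairs $(r_1,r_2)$ with a fixed sum, and its columns are the pairs $(r_3,r_4)$ with a fixed sum. The unprimed part of $X_d$ contributes one block with third label $c$, namely the matrix multiplication tensor $\sum_{i,j}x_iy_jz_{ij}$ of this rectangle. The primed part contributes each coordinate point of the rectangle as a separate block.

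Let $\Gamma_c$ be the group of row and column permutations. It has two orbits on these blocks. Their semidirect sums are a matrix multiplication tensor and a unit tensor, so (ii) holds. Let $P$ be induced by the uniform distribution on the $2d^4$ terms of $X_d$. Then $P(s)=\dim V^1_{s_1}\dim V^2_{s_2}/(2d^4)$, so (i) holds. Moreover $P_i(a)=\dim V^i_a/\dim V^i$, so (iii) is the assumption $\rho(X_d)\le1$.

For $c=(0,1-d,1-d)$ the rectangle has size $d\times d$. By Theorem~\ref{thm:heredity}, the tensor $A=\sum_{i,j\in[d]}x_iy_jz_{ij}$ satisfies the hypothesis of Lemma~\ref{lem:delete}, and that lemma gives the claim.
\end{proof}

To create linear dependencies among slices we apply a Fourier transform to a Cayley graph. This step has a small loss. We remove the loss by extracting many copies of $\Ds$ from a single cyclic group.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
By Lemmas~\ref{lem:W} and~\ref{lem:X}, the conclusion of Lemma~\ref{lem:graph} holds for all powers of two. Let $k\ge2$, let $q_1,\dots,q_k$ be the first $k$ odd primes, and put $M=q_1\cdots q_k$. By Bertrand's postulate, $\log M=O(k^2)$. All implied constants below are independent of $k$.

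Let $S\subseteq\Z_M$ consist of the $2^k$ residues that are $0$ or $1$ modulo every $q_l$, and let
\[
C=\sum_{u\in\Z_M}\sum_{e\in S}x_u\,y_{u+e}\,z_{u,e}.
\]
Lemma~\ref{lem:graph}, for a power of two $d$ with $M\le d<2M$, gives $\varphi(C)\le2M\cdot2^{k(1-p)}$.

Let $\zeta$ be a primitive $M$-th root of unity, and put $m=\lfloor M/4\rfloor\ge M/8$. Substitute
\[
x_u\mapsto\sum_{\alpha\in[2m]}\zeta^{\alpha u}x_\alpha,\qquad
y_w\mapsto\sum_{\beta\in[m]}\zeta^{\beta w}y_\beta,\qquad
z_{u,e}\mapsto\frac1M\sum_{\gamma=m}^{2m-1}\zeta^{-\gamma u}z_{\gamma,e}.
\]
The sum over $u$ forces $\alpha+\beta\equiv\gamma\pmod M$, which in these ranges is an equality of integers. Hence $C$ restricts to
\[
C'=\sum_{\gamma=m}^{2m-1}\ \sum_{\beta\in[m]}x_{\gamma-\beta}\,y_\beta\sum_{e\in S}\zeta^{\beta e}z_{\gamma,e}.
\]
Put $v_\beta=(\zeta^{\beta e})_{e\in S}$. Let $Y$ and $Z$ be the tensors $D(v)$ for the vectors $v_\beta$ with $\beta\in\Z_M$ and with $\beta\in[m]$, respectively. Grade $C'$ by the labels $\alpha,\beta,-\gamma$. Then $\widehat{C'}=\un m\ot Z$, and Lemma~\ref{lem:cut} with $L_1=L_2=M$ gives
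\[
m\,\varphi(Z)\le O(\log M)\cdot M^p\cdot2M\cdot2^{k(1-p)}.
\]
Since $Z$ has format $(m,m,2^k)$, we get $\rho(Z)=O(\log M)$.

The diagonal matrix $\operatorname{diag}(\zeta^e)_{e\in S}$ sends $v_\beta$ to $v_{\beta+1}$, so $\Z_M$ permutes the summands of $Y$ transitively. Lemma~\ref{lem:homog}(2) gives $\rho(Y)=O(\log^2M)=O(k^4)$.

By the Chinese remainder theorem, $v_\beta=\bigotimes_{l=1}^k(1,\zeta_l^\beta)$, where $\zeta_l$ is a primitive $q_l$-th root of unity, and the residues of $\beta$ modulo the $q_l$ can be chosen independently. The summands of $Y$ for which all these residues lie in $\{0,1,2\}$ form a tensor isomorphic to $\Ds^{\ot k}$. By Lemma~\ref{lem:homog}(1), $\rho(\Ds)^k=O(k^4)$. Letting $k\to\infty$ gives $\rho(\Ds)\le1$.
\end{proof}

\section{From three points on a line to all tensors}\label{sec:all}

\subsection{Vector configurations}\label{sec:config}

\begin{lemma}\label{lem:config}
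If $\Ds$ satisfies the dimension bound, then so does $D(v)$ for every configuration $v$ of $r$ vectors in $\C^c$.
\end{lemma}

\begin{proof}
The group $S_3$ permutes the vectors $(1,0)$, $(0,1)$ and $(-1,-1)$ by linear maps. So $S_3^c$ permutes the summands of $\Ds^{\ot c}$ transitively. By Lemma~\ref{lem:homog}(1), every semidirect sum of these summands satisfies the dimension bound. The summands correspond to the $c$-fold tensor products of $(1,0)$, $(0,1)$ and $(1,1)$. In particular, they include all coordinate points of $\C^I$ for $I=\{0,1\}^c$.

Suppose first that all $v_{hg}$ lie in $\{0,1\}$. Put $u_h=\bigotimes_{g\in[c]}(1,v_{hg})\in\C^I$ and $A=D(u)$. Then $A$ is a semidirect sum of summands of $\Ds^{\ot c}$, so the hypothesis of Lemma~\ref{lem:delete} holds. Let $G\subseteq I$ consist of the $c$ strings of Hamming weight one. The entry of $u_h$ at the string with its $1$ in position $g$ is $v_{hg}$. Hence $D(v)=A|_G$ satisfies the dimension bound.

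For general $v$ we decompose powers into $0/1$ tensors, as in~\cite{KM}. The tensor $D(v)^{\ot N}$ comes from $r^N$ vectors in $\C^{c^N}$. Their entries are monomials of degree $N$ in the $v_{hg}$, so they take at most $(N+1)^{rc}$ values. Thus $D(v)^{\ot N}$ is a linear combination of at most that many tensors of $0/1$ configurations, all of the same format. It follows that $\rho(D(v))^N\le(N+1)^{rc}$ for all $N$.
\end{proof}

\subsection{Arbitrary tensors}\label{sec:alltensors}

Very rectangular matrix multiplication has nearly minimal asymptotic rank. Define $\omega(k)$ by
\[
\AR\bigl(E_1(n)\ot E_2(n)\ot E_3(n^k)\bigr)=n^{\omega(k)},
\]
which does not depend on $n\ge2$.

\begin{theorem}[\cite{LR}]\label{thm:LR}
$\lim_{k\to\infty}(\omega(k)-k)=1$.
\end{theorem}

\begin{theorem}\label{thm:all}
If $\Ds$ satisfies the dimension bound, then $\varphi(T)\le F_\theta(T)$ for every tensor $T$.
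\end{theorem}

\begin{proof}
Let $T\ne0$ have format $(n,n,c)$. By a linear map on the third factor, $T$ is a restriction of $E_1(n)\ot E_2(n)=\sum_{i,j}x_iy_jz_{ij}$. So the rank $r_N$ of $(T\ot E_3(n^k))^{\ot N}$ is at most $n^{\omega(k)N+o(N)}$. A rank decomposition exhibits this power as a restriction of $D(v)$, where $v$ lists the third factors of the $r_N$ rank-one terms. These vectors lie in $\C^{c^N}$, so Lemma~\ref{lem:config} gives
\[
\bigl(\varphi(T)\,n^{kp}\bigr)^N\le r_N^p\,c^{N(1-p)} .
\]
Letting $N\to\infty$ yields $\varphi(T)\le n^{p(\omega(k)-k)}c^{1-p}$. By Theorem~\ref{thm:LR},
\begin{equation}\label{eq:square}
\varphi(T)\le n^pc^{1-p}.
\end{equation}
If $T$ has format $(n_1,n_2,n_3)$, then $T\ot E_1(n_1)\ot E_2(n_2)$ has equal first and second dimensions and the same value of $\rho$. Hence every tensor satisfies the dimension bound.

Now fix bases for $T$, and split each factor of $T^{\ot N}$ according to the type of the index sequence. This writes $T^{\ot N}$ as a sum of polynomially many tensors. A non-zero one has types $P_1,P_2,P_3$ that are the marginals of a distribution $P$ on $\supp T$, and its $i$-th dimension is at most $2^{NH(P_i)}$. The dimension bound and subadditivity give
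\[
\varphi(T)^N\le N^{O(1)}\max_P2^{N\sum_i\theta_iH(P_i)} .
\]
Take $N$-th roots, let $N\to\infty$, and minimize over the bases.
\end{proof}

\subsection{Proof of the main theorem}

We now drop the assumption~\eqref{eq:standing}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with an observation. Suppose that $\theta\in\Theta$ and that $\varphi\le F_\theta$ on the three tensors $E_i(2)$. Since $F_\theta(E_i(2))\le2^{1-\theta_i}$, we have $\theta_i(\varphi)\ge\theta_i$ for all $i$. The entries of $\theta(\varphi)$ sum to at most $1$ by Lemma~\ref{lem:lower}, so $\theta(\varphi)=\theta$.

$(4)\Rightarrow(3)$. By the observation, $\theta(\varphi)=\theta$. Lemma~\ref{lem:lower} and~\eqref{eq:F} then give $\varphi\ge F_\theta$ on tight tensors.

$(3)\Rightarrow(2)$. Up to a change of bases, the non-zero tensors in $\C^2\ot\C^2\ot\C^2$ are $\un1$, the $E_i(2)$, $\Ws$ and $\un2$. All of them are tight.

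$(3)\Rightarrow(1)$. The tensor $\cw_2$ is tight, so $3\le\varphi(\cw_2)=F_\theta(\cw_2)\le3$.

It remains to show that each of (1) and (2) implies (4). In both cases $\theta(\varphi)\in\Theta$. Under (2) this is the observation. Under (1) we use the classical analysis of Coppersmith and Winograd~\cite[\S6]{CW90}: the power $\cw_2^{\ot3N}$ restricts to a direct sum of $(27/4)^{N-o(N)}$ copies of $E_1(2^N)\ot E_2(2^N)\ot E_3(2^N)$. Hence $27\ge\frac{27}4\,2^{3-\sum_i\theta_i(\varphi)}$, that is, $\sum_i\theta_i(\varphi)\ge1$. Lemma~\ref{lem:lower} gives equality.

Put $\theta=\theta(\varphi)$. If all $\theta_i$ are positive, then $\Ds$ satisfies the dimension bound by Theorem~\ref{thm:small}. Otherwise we permute the three factors so that $\theta_3=0$. Then $p=1$, and the dimension bound for $\Ds$ reads $\varphi(\Ds)\le3$, which holds because $\Ds\le\un3$. In either case Theorem~\ref{thm:all} gives (4).
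\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Every spectral point is at least $3$ on $\cw_2$. By Theorem~\ref{thm:duality}, statement (a) therefore says that every spectral point satisfies (1). By Theorem~\ref{thm:main}, it is equivalent to (e) and to (f).

If (a) holds, then every spectral point satisfies (4). Write a non-zero tensor $T$ in its concise format $(n_1,n_2,n_3)$, so that the $n_i$ are its flattening ranks. Then $\varphi(T)\le\prod_in_i^{\theta_i}\le\max_in_i$ for all $\varphi$. Flattening ranks are lower bounds on asymptotic rank, so Theorem~\ref{thm:duality} gives (d). Finally, $\text{(d)}\Rightarrow\text{(c)}\Rightarrow\text{(b)}\Rightarrow\text{(a)}$, because tight tensors are free and $\cw_2$ is tight.
\end{proof}

\begin{remark}[A test on matrix pencils]
The derivation of~\eqref{eq:square} from the dimension bound for $\Ds$ evaluates $\rho$ only on formats $(r,r,c)$, and uses $\theta$ only through $p$. It is therefore valid for every spectral point with $\varphi(E_3(m))=m^p$ and $p>0$, if $\rho$ is read as $\varphi/(r^pc^{1-p})$. So the single inequality $\varphi(\Ds)\le3^p2^{1-p}$ also forces $\varphi(\cw_2)=3$. In particular, any spectral point with $\varphi(\un{2,2,2})>4$ must violate this inequality.
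\end{remark}

\appendix
\section{Arbitrary tensors as degenerations of tight tensors}\label{sec:envelope}

It was shown in~\cite{nonfree} that a concise free tensor can degenerate to a concise non-free one. The construction below shows that, after multiplication by a unit tensor, every tensor is a degeneration of a tight tensor only three times as large. It is independent of Sections~\ref{sec:criterion}--\ref{sec:all}.

\begin{proof}[Proof of Theorem~\ref{thm:envelope}]
Define
\[
S=\sum_{i,j,k\in[n]}\ \sum_{u\in[2n]}T_{ijk}\;x_{i,\,u+j}\;y_{j,\,u+k}\;z_{k,\,u+i},
\]
with all variables indexed by $[n]\times[3n]$. The three maps
\[
x_{i,a}\mapsto(a,\,i),\qquad y_{j,b}\mapsto(-b-j,\,b),\qquad z_{k,c}\mapsto(k,\,-c-k)
\]
are injective, and they sum to zero on every term of $S$. Composing them with a linear form $\Z^2\to\Z$ that is injective on their finitely many values shows that $S$ is tight.

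Let $\zeta$ be a primitive $2n$-th root of unity, and substitute
\[
x_{i,a}\mapsto\sum_{\alpha\in[n]}\zeta^{\alpha a}x_{i,\alpha},\qquad
y_{j,b}\mapsto\sum_{\beta\in[n]}\zeta^{\beta b}y_{j,\beta},\qquad
z_{k,c}\mapsto\frac1{2n}\sum_{\gamma\in[2n]}\zeta^{-\gamma c}z_{k,\gamma}.
\]
The sum over $u$ forces $\gamma=\alpha+\beta$, so $S$ restricts to
\[
\sum_{\alpha,\beta\in[n]}\ \sum_{i,j,k}\zeta^{\alpha j+\beta k-(\alpha+\beta)i}\,T_{ijk}\;x_{i,\alpha}\,y_{j,\beta}\,z_{k,\alpha+\beta}.
\]
Give $x_{i,\alpha}$, $y_{j,\beta}$ and $z_{k,\gamma}$ the weights $2\alpha^2$, $2\beta^2$ and $-\gamma^2$. Each term has weight $(\alpha-\beta)^2$, so exactly the $n$ blocks with $\alpha=\beta$ survive. They use disjoint variables, and each becomes $T$ after rescaling its variables. Hence $S$ degenerates to $T\ot\un n$.

Applying this to $T^{\ot N}$ and using Theorem~\ref{thm:duality}, we obtain $n^N\AR(T)^N\le(3n^{2N})^{\sigma_{\mathrm{tight}}}$. Letting $N\to\infty$ gives $\AR(T)\le n^{2\sigma_{\mathrm{tight}}-1}$. The other two inequalities follow from the inclusions between the classes.
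\end{proof}

\end{document}
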